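# Hölder regularity and vacuum formation for first-order mean field games and planning problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the first-order mean field game system with quadratic Hamiltonian and a coupling of power type, in any dimension. Every weak solution has a locally Hölder continuous density. The value function is smooth where the density is positive, and is $C^{1,\alpha}$ up to the free boundary. No assumption on boundary data is needed. We also show that the free boundary cannot be avoided: in every dimension $d\ge2$, smooth strictly positive marginals can produce an open vacuum region, so that the planning problem has no classical solution. As applications, the optimal measure on paths is unique, and the flux in the homogeneous congested traffic equation is Hölder continuous.

## 1. Introduction

We consider the system

$$-u_t+\tfrac12|Du|^2=f(m),\qquad m_t-\operatorname{div}_x(mDu)=0. \tag{1}$$

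With $m(0)$ and $m(T)$ prescribed, this is the mean field planning problem. It is the optimality system for minimizing

$$\mathcal B(m,v)=\iint \tfrac12m|v|^2+F(m)\quad\text{subject to}\quad m_t+\operatorname{div}_x(mv)=0,\qquad F(m)=\int_0^mf. \tag{2}$$

The model coupling is $f(m)=m^\theta$ with $\theta>0$. More generally, we assume that $f\in C([0,\infty))\cap C^\infty(0,\infty)$ satisfies

$$f(0)=0,\qquad f'(m)\ge\Lambda^{-1}m^{\theta-1},\qquad |f^{(k)}(m)|\le\Lambda m^{\theta-k}\quad(k=1,2,3). \tag{F}$$

### Previous results

Weak solutions were constructed by Cardaliaguet [3] for the problem with a terminal cost. For the planning problem they were constructed by Orrieri, Porretta and Savaré [19] on $\mathbb R^d$, and by Graber, Mészáros, Silva and Tonon [11] on the torus. In general dimension, the density is known to satisfy $L^\infty$ bounds [13, 20] and Sobolev estimates [10, 11]. Solutions with smooth positive data are known to be smooth under the condition $f(0^+)=-\infty$, which excludes power couplings (Lions [14], Muñoz [17], Porretta [20]).

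Much more is known for $d=1$. Mimikos-Stamatopoulos and Muñoz [16] removed the condition $f(0^+)=-\infty$. For compactly supported data with suitable nondegeneracy, Cardaliaguet, Muñoz and Porretta [4] proved that $m$ and $Du$ are Hölder continuous, and Muñoz [18] obtained the optimal exponents.

For $d\ge2$ this left two basic questions.

1. Is the density of a weak solution continuous? (See the introduction of [4].)
2. Do smooth positive data give a classical solution without the condition $f(0^+)=-\infty$? (This is stated as open in the introduction of [16].)

We answer the first question positively and, for the planning problem, the second negatively.

### Notation and weak solutions

Write $z=(t,x)$ and $\nabla=(\partial_t,D)$. The operator $\operatorname{div}$ and the balls $B_r$ refer to space-time, while $\Delta$ acts in $x$ only. Put

$$p=1+\theta,\quad q=1+1/\theta,\quad \phi=-u,\quad v=D\phi,\quad P=f(m),\quad J=m\,(1,v).$$

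A *weak solution* in an open set $\Omega\subset\mathbb R^{1+d}$ is a pair with $0\le m\in L^p_{\rm loc}$, $\phi\in L^1_{\rm loc}$ and $(1+m)|v|^2\in L^1_{\rm loc}$ such that, in distributions,

$$\phi_t+\tfrac12|v|^2\le P,\qquad \operatorname{div}J=0, \tag{3}$$

$$\operatorname{div}\big(Z(\phi)J\big)=Z'(\phi)\,m\big(P+\tfrac12|v|^2\big)\qquad\text{whenever } Z'\in C_c(\mathbb R). \tag{4}$$

This is the definition of [19, §6.4] with all boundary and global conditions removed.

### Results

**Theorem A.** Let $d\ge1$ and assume (F). There is $\alpha=\alpha(d,\theta,\Lambda)\in(0,1)$ such that every weak solution in $\Omega$, after modification on a null set, has the following properties.

1. $\sqrt{f(m)}\in C^{0,\alpha}_{\rm loc}(\Omega)$. In particular, $m$ is locally Hölder continuous.
2. On the open set $O=\{m>0\}$, the functions $u$ and $m$ are smooth and solve (1) classically. They are real analytic there if $f$ is analytic on $(0,\infty)$.
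3. $u|_O$ is the restriction of a function in $C^{1,\alpha}_{\rm loc}(\Omega)$.

If $\Omega=B_1$ and $|u|\le1$, then

$$\|\sqrt{f(m)}\|_{C^{0,\alpha}(B_{1/2})}+\|\nabla u\|_{C^{0,\alpha}(O\cap B_{1/2})}\le C(d,\theta,\Lambda).$$

**Theorem B.** Let $d\ge2$ and $f(m)=m^\theta$ with any $\theta>0$. There are $T>0$ and strictly positive probability densities $m_0,m_T\in C^\infty(\mathbb T^d)$ for which the minimizer of (2) vanishes on a nonempty open subset of $(0,T)\times\mathbb T^d$. For these data, (1) has no solution $(u,m)\in C^2\times C^1$ on $[0,T]\times\mathbb T^d$.

An example of a vanishing density in the presence of an external potential appears in [1]. Theorem B involves no potential.

**Corollary C.** Assume (F). Let $m_0,m_1\in L^p(\mathbb R^d)$ be probability densities with finite second moments, and let $(m,v)$ minimize (2) with $T=1$. There is exactly one probability measure on $C([0,1];\mathbb R^d)$ that has time marginals $m(t)\,dx$ and is concentrated on integral curves of $v$. It is concentrated on curves which, for $0<t<1$, are smooth, stay in $\{m>0\}$, solve $\ddot\gamma=DP(t,\gamma)$, and do not meet one another.

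Thus the optimal dynamic plan of [19, §7] is unique.

**Corollary D.** Let $s>1$ and $d\ge2$. Let $\psi\in W^{1,s}_{\rm loc}$ be a weak solution, in an open subset of $\mathbb R^d$, of

$$\operatorname{div}_x\Big((|D\psi|-1)_+^{s-1}\frac{D\psi}{|D\psi|}\Big)=0.$$

Then $(|D\psi|-1)_+D\psi/|D\psi|$ is locally Hölder continuous.

Continuity of this field was proved in [21, 5, 2]. Its Hölder continuity is listed as open in [23, Remark 3.8]. Corollary D settles the case of zero right-hand side.

**Scope.** Inside the vacuum, $u$ is only a subsolution and may jump in time, so the restriction to $O$ in Theorem A is necessary. If $\psi$ is $(2+2/\theta)$-harmonic, then $u=-\psi(x)$ and $m^\theta=|D\psi|^2/2$ form a weak solution. Hence for $d\ge2$ our exponent cannot exceed the optimal exponent for the planar $(2+2/\theta)$-Laplacian, which tends to $1/3$ as $\theta\to0$ [12]. We do not determine the best $\alpha$, and we do not treat nonquadratic or $x$-dependent Hamiltonians.

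### Method

We use Lions' reformulation of (1) as a degenerate elliptic equation, together with Bernstein's method [14]. A weighted interior gradient bound (Lemma 3) leads to a modulus of continuity for $P$ that depends only on $\sup|u|$. This step follows the approach of Colombo and Figalli [5] to Lipschitz solutions of very degenerate equations.

The main step is to make this modulus improve itself. Where $P$ is small, $u$ is almost affine near an optimal trajectory. This is a quantitative form of the regularity of subsolutions along calibrated curves in weak KAM theory [7]. A Galilean boost and an anisotropic dilation then restore the normalization and multiply $P$ by $4$. The resulting iteration is an instance of intrinsic scaling [6].

Theorem B perturbs a lattice of self-similar solutions, whose one-dimensional version is in [4]. Its mechanism is related in spirit to Loeper's counterexamples in optimal transport [15].

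Besides classical elliptic theory [8, 9], we use the following case of Savin's small perturbation theorem [22].

> **(S)** Let $\mathsf b(\zeta)$ be a smooth field of positive definite matrices and let $c_0>0$. There is $c_1>0$ such that every smooth solution of $\operatorname{tr}(\mathsf b(\nabla\psi)\nabla^2\psi)=0$ in $B_{1/2}$ with $|\psi|\le c_1$ satisfies $\|\psi\|_{C^2(B_{1/4})}\le c_0$. The constant $c_1$ depends only on the dimension, on $c_0$, and on the ellipticity constants and $C^2$ norm of $\mathsf b$ on $\{|\zeta|\le c_0\}$.

A constant is *universal* if it depends only on $d,\theta,\Lambda$. Cutoff functions $\chi$ are smooth and compactly supported, with $0\le\chi\le1$.

## 2. Preliminaries

For a function $w$, write $h_w=w_t+\frac12|Dw|^2$. By (3) and Jensen's inequality, the mollifications $\phi^j$ and $P^j$ satisfy

$$h_{\phi^j}\le P^j. \tag{5}$$

**Lemma 1.** Every weak solution has $\phi\in L^\infty_{\rm loc}$.

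*Proof.* The definition is invariant under $(\phi,m)(t,x)\mapsto(-\phi,m)(-t,x)$, so it suffices to bound $y=\max(\phi,1)$.

Let $r\ge1$. Multiply (5) by $\zeta(\phi^j)$, where $0\le\zeta\in C_c(\mathbb R)$. Let $j\to\infty$, and then let $\zeta(s)\uparrow s^{r-1}1_{s>1}$. Provided $y^r$ and $y^{r-1}P$ are locally integrable, we obtain

$$\tfrac1r\partial_ty^r+\tfrac12y^{r-1}|Dy|^2\le y^{r-1}P.$$

Consequently

$$\operatorname*{ess\,sup}_t\int\chi^2y^r\,dx+\iint\chi^2y^{r-1}|Dy|^2\le Cr\iint\big(\chi^2y^{r-1}P+|\nabla\chi|y^r\big). \tag{6}$$

The case $r=1$ and Poincaré's inequality give $y\in L^2_{\rm loc}$.

Suppose now that $y\in L^{r+1}_{\rm loc}$, and put $k=r+1-2q$. Then

$$y^{r-1}P\le y^{r+1}+y^kP^q,\qquad P^q\le Cm^p.$$

If $k\le0$, then $y^kP^q\le Cm^p$ is locally integrable.

If $k>0$, then $y\in L^{2q}_{\rm loc}$, so $y|J|\in L^1_{\rm loc}$. By dominated convergence, (4) extends to $Z(s)=\int_0^s\zeta$ with $\zeta(s)=\min(s_+,M)^k$. Here $0\le Z(\phi)\le y\zeta(\phi)$. Test (4) with $\chi^{2q}$ and absorb the term containing $|v|$. With $L=1+\|\nabla\chi\|_\infty$, this gives

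$$\iint\chi^{2q}\zeta(\phi)m^p\le CL^2\iint\chi^{2q-2}\zeta(\phi)\,m\,y^2.$$

Apply Hölder's inequality and let $M\to\infty$ to get

$$\iint\chi^{2q}\phi_+^km^p\le CL^{2q}\iint_{\operatorname{supp}\chi}y^{r+1}.$$

Fix a ball $B_{2R}\Subset\Omega$ and let $R\le R'<R''\le2R$. Since $y\ge1$, in both cases

$$\int_{B_{R'}}y^{r-1}P\le C(R''-R')^{-2q}\int_{B_{R''}}y^{r+1},$$

where $C$ may depend on the solution and on $R$, but not on $r$.

Let $\kappa=1+2/(d+2)$. The Hölder and Sobolev inequalities in $x$ give

$$\iint\chi^{2\kappa}y^{1+\kappa r}\le C\Big(\operatorname*{ess\,sup}_t\int\chi^2y^r\,dx\Big)^{\kappa-1}\iint|D(\chi y^{(r+1)/2})|^2.$$

Combining these estimates with (6), we find

$$\int_{B_{R'}}y^{1+\kappa r}\le\Big(\frac{Cr^3}{(R''-R')^{2q}}\int_{B_{R''}}y^{1+r}\Big)^\kappa.$$

Moser's iteration over $r=1,\kappa,\kappa^2,\dots$ bounds $y$ on $B_R$. ∎

Thus (4) also holds with $Z(s)=s$, and this is the only case we use from now on. By a *solution* we mean a pair with the stated integrability and with $\phi$ locally bounded, which satisfies (3), and satisfies (4) for $Z(s)=s$.

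**Rescaling.** Let $\tau,a>0$, $b\in\mathbb R^d$ and $c\in\mathbb R$. Put $\ell_b(t,x)=b\cdot x-\frac12|b|^2t$ and

$$X(t,x)=z_0+\tau(t,\,tb+ax),\qquad \tilde\phi=\frac{\phi\circ X-c-\ell_b(X-z_0)}{\tau a^2},\qquad \tilde m=a^{-2/\theta}m\circ X. \tag{7}$$

Direct substitution shows that $(\tilde\phi,\tilde m)$ is a solution for the coupling $\tilde f(m)=a^{-2}f(a^{2/\theta}m)$. This coupling satisfies (F) with the same constants. Moreover,

$$\tilde P=a^{-2}P\circ X,\qquad \tilde v=(v\circ X-b)/a.$$

A solution in $B_1$ is *normalized* if $|\phi|\le1$. Any solution can be normalized near any point, by taking $b=0$, $\tau a^2$ equal to a local bound for $|\phi|$, and $\tau$ small. If $\phi$ is normalized and $z_0\in B_{1/2}$, then $\phi(z_0+(t/4,x/2))$ is also normalized. We call this *recentering*.

**The Hopf–Lax inequality.** If $w$ is smooth and $h_w\le M$ in a convex open set, integration along segments gives

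$$w(t,x)-w(s,y)\le\frac{|x-y|^2}{2(t-s)}+M(t-s)\qquad(s<t). \tag{8}$$

By (5), the same holds for $\phi$ at all its Lebesgue points in any convex open set where $P\le M$.

**The duality gap.** Let $F^*(s)=\int_0^{s_+}f^{-1}$. For Lipschitz $w$, define

$$\begin{aligned}\mathcal E(w)&=F^*(h_w)-J\cdot\nabla w+\tfrac12m|v|^2+F(m)\\&=\tfrac12m|Dw-v|^2+\big[F^*(h_w)+F(m)-mh_w\big]\ \ge0.\end{aligned} \tag{9}$$

If $\mathcal E(w_j)\to0$ at a point, then $(h_{w_j})_+\to P$ there. If also $m>0$ at that point, then $Dw_j\to v$.

## 3. A universal modulus of continuity

For $0<\varepsilon\le1$, choose $\mu_\varepsilon\in C^\infty(\mathbb R)$ such that

$$\mu_\varepsilon>0,\qquad \mu_\varepsilon'>0,\qquad \mu_\varepsilon=f^{-1}\text{ on }[\varepsilon,\infty),\qquad s\mu_\varepsilon(s)\ge-1.$$

Let $g_\varepsilon$ be the primitive of $\mu_\varepsilon$ that equals $F^*$ on $[\varepsilon,\infty)$. Then $g_\varepsilon\to F^*$ locally uniformly. The function $G_\varepsilon(\xi)=g_\varepsilon(\xi_0+\frac12|\xi'|^2)$ on $\mathbb R^{1+d}$ has positive definite Hessian.

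An *$\varepsilon$-solution* is a function $w\in C^\infty(B_{7/8})$ with $|w|\le1$ and $\varepsilon|Dw|^2\le1$ that solves the Euler–Lagrange equation of $G_\varepsilon$:

$$\operatorname{div}(\mu_\varepsilon(h)\,e)=0,\qquad\text{where } h=h_w,\quad e=(1,Dw). \tag{10}$$

**Lemma 2.** For every normalized solution there are $\varepsilon_j$-solutions $w_j$, with $\varepsilon_j\to0$, such that $(h_{w_j})_+\to P$ a.e. in $B_{7/8}$ and $Dw_j\to v$ a.e. in $B_{7/8}\cap\{m>0\}$.

*Proof.* Let $B=B_{7/8}$, and let $\chi$ be a cutoff in $B_1$ equal to $1$ on $B$. By (3) and (4),

$$\int\chi J\cdot\nabla\phi^j=-\int\phi^jJ\cdot\nabla\chi\longrightarrow-\int\phi J\cdot\nabla\chi=\int\chi m\big(P+\tfrac12|v|^2\big).$$

Also $F^*(h_{\phi^j})\le F^*(P^j)$, and $F^*(P^j)\to F^*(P)=mP-F(m)$ in $L^1_{\rm loc}$. Hence $\int\chi\,\mathcal E(\phi^j)\to0$.

Smooth data on a ball satisfy the bounded slope condition. By the Hilbert–Haar theorem [9, Ch. 1], the functional $\int_BG_\varepsilon(\nabla w)$ has a minimizer among Lipschitz functions equal to $\phi^j$ on $\partial B$. Its Lipschitz constant is at most some $L_j$ independent of $\varepsilon$, and $|w|\le1$ by the maximum principle. It is smooth in $B$ by the De Giorgi–Nash and Schauder theorems.

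Enlarge $L_j$ so that it also bounds $|\nabla\phi^j|$. Choose $\varepsilon_j\to0$ so that $\varepsilon_jL_j^2\le1$ and $|g_{\varepsilon_j}-F^*|\le1/j$ on $\{|s|\le L_j+L_j^2\}$. Let $w_j$ be the corresponding minimizer. Since $\int_BJ\cdot\nabla(w_j-\phi^j)=0$, minimality gives

$$\int_B\mathcal E(w_j)\le\int_B\mathcal E(\phi^j)+C/j\longrightarrow0.$$

Pass to a subsequence along which $\mathcal E(w_j)\to0$ a.e. ∎

Let $w$ be an $\varepsilon$-solution. On $\{h>\varepsilon\}$, put $A=\mu_\varepsilon(h)/\mu_\varepsilon'(h)$, and let $A'$ be its derivative in $h$. Since $A=mf'(m)$ evaluated at $m=f^{-1}(h)$, assumption (F) gives

$$h/C\le A\le Ch,\qquad |A'|\le C.$$

We have $\nabla h=\nabla^2w\,e$, so (10) becomes

$$e\cdot\nabla h+A\Delta w=\nabla^2w(e,e)+A\Delta w=0. \tag{11}$$

The linearized operator and its quadratic form are

$$\begin{aligned}\mathcal L\psi&=\nabla^2\psi(e,e)+A\Delta\psi+2Dh\cdot D\psi+A'\Delta w\;e\cdot\nabla\psi\\&=\frac1{\mu_\varepsilon'(h)}\operatorname{div}\big(\nabla^2G_\varepsilon(\nabla w)\nabla\psi\big),\\ \Gamma(\psi)&=(e\cdot\nabla\psi)^2+A|D\psi|^2.\end{aligned}$$

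The chain rule reads $\mathcal L(k(\psi))=k'(\psi)\mathcal L\psi+k''(\psi)\Gamma(\psi)$, and $\mathcal L$ annihilates every first derivative of $w$. Set

$$W=e\cdot\nabla w=h+\tfrac12|Dw|^2,\qquad S=\sum_{i=1}^d\Gamma(w_{x_i})=|Dh|^2+A|D^2w|^2.$$

Then

$$\mathcal Lh=S,\qquad \mathcal LW=2S,\qquad \mathcal Lw=2Dh\cdot Dw+A'W\Delta w. \tag{12}$$

**Lemma 3.** There are universal $\sigma\in(0,\frac12]$ and $K\ge1$ such that every $\varepsilon$-solution satisfies

$$h^{1-\sigma}W^\sigma\le K\qquad\text{in }B_{3/4}\cap\{h>0\}.$$

In particular, $h\le K$ in $B_{3/4}$, and $|\nabla w|\le C_\delta$ in $B_{3/4}\cap\{h\ge\delta\}$ for each $\delta>0$.

*Proof.* Let $\Phi=h^{1-\sigma}W^\sigma$ where $h>0$, and $\Phi=0$ elsewhere. On $\{h>\varepsilon\}$, put $\Sigma=\sqrt{S/h}$. By (11),

$$\Gamma(h)=A^2(\Delta w)^2+A|Dh|^2\le ChS.$$

Therefore $\Gamma(W)\le2\Gamma(h)+2|Dw|^2S\le CWS$. Since $h\le W$, it follows that

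$$\Gamma(\log h)+\Gamma(\log W)\le C\Sigma^2.$$

We also have the identity

$$(1-\sigma)\Gamma(\log h)+\sigma\Gamma(\log W)=\Gamma(\log\Phi)+\sigma(1-\sigma)\Gamma(\log h-\log W).$$

Together with (12), this gives, for a small universal $\sigma$,

$$\mathcal L\log\Phi\ge(1-C\sigma)\Sigma^2-\Gamma(\log\Phi)\ge\tfrac12\Sigma^2-\Gamma(\log\Phi). \tag{13}$$

Let $\chi$ be a cutoff in $B_{7/8}$ equal to $1$ on $B_{3/4}$, and let $\kappa\in(0,1)$. Consider a point where $\chi^2\exp(\kappa w^2/2)\,\Phi$ attains a positive maximum. It suffices to bound $\chi^2\Phi$ there.

If $h\le\varepsilon$ at this point, then $\Phi^2\le hW\le2$. If $W\le1$, then $\Phi\le1$. So assume $h>\varepsilon$ and $W\ge1$. The first-order condition gives

$$\Gamma(\log\Phi)\le2\kappa^2\Gamma(w)+CW/\chi^2.$$

Since $|Dh|\le\sqrt W\,\Sigma$ and $|\Delta w|\le C\Sigma$, we have

$$|\mathcal Lw|\le CW\Sigma,\qquad |\mathcal L\chi|\le CW+C\sqrt W\,\Sigma,\qquad \Gamma(\chi)\le CW.$$

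The second-order condition and (13) now yield

$$0\ge\tfrac12\Sigma^2+(\kappa-2\kappa^2)\Gamma(w)-C\kappa W\Sigma-\frac{C\sqrt W\,\Sigma}{\chi}-\frac{CW}{\chi^2}.$$

Use $\Gamma(w)\ge W^2$ and Young's inequality. For $\kappa<1/2$ we get

$$0\ge(\kappa-C\kappa^2)W^2-CW/\chi^2.$$

For a small universal $\kappa$, this gives $\chi^2\Phi\le\chi^2W\le C$. ∎

**Lemma 4.** For each $\delta\in(0,1)$ there are $r_\delta\in(0,\frac18)$ and $C_\delta$ with the following property. Let $w$ be an $\varepsilon$-solution with $\varepsilon<\delta/8$, and suppose $h(z_0)\ge\delta$ at some $z_0\in B_{5/8}$. Then

$$h\ge\delta/2\quad\text{and}\quad|\nabla w|+|\nabla^2w|\le C_\delta\qquad\text{in }B_{r_\delta}(z_0).$$

*Proof.* Constants in this proof may depend on $\delta$.

*Step 1: a scale at which the Hessian is small.* Let $\mathsf a=\nabla^2G_\varepsilon(\nabla w)$ on $\{h>\delta/4\}$ and $\mathsf a=I$ elsewhere. By Lemma 3, $\mathsf a$ is uniformly elliptic in $B_{3/4}$.

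Choose a smooth convex function $\omega$ with $\omega=0$ on $(-\infty,\delta/3]$ and $\omega'=1$ on $[\delta/2,\infty)$. Put

$$k=\omega(h),\qquad g=|\nabla^2w|\,1_{\{h>\delta/2\}}.$$

On $\{h>\delta/2\}$, the quantity $S$ controls $|D^2w|^2+|Dw_t|^2$, and hence also $w_{tt}^2$ by (11). Thus (12) gives

$$0\le k\le K,\qquad \operatorname{div}(\mathsf a\nabla k)\ge cg^2.$$

Let $\eta\in(0,1)$ be small. Among the radii $r=4^{-i}/32$ with $0\le i\le K/\eta$, there is one for which

$$\sup_{B_{4r}(z_0)}k-\sup_{B_r(z_0)}k\le\eta.$$

Replace $w$ by $w(z_0+r\,\cdot)/r$. This preserves (10) and the gradient bounds of Lemma 3.

The function $Y=\sup_{B_4}k-k+\eta$ satisfies

$$\eta\le Y\le K+1,\qquad \inf_{B_1}Y\le2\eta,\qquad -\operatorname{div}(\mathsf a\nabla Y)\ge cg^2.$$

The weak Harnack inequality [8, Theorem 8.18] gives $\int_{B_2}Y\le C\eta$. Testing with $\chi^2Y^{-1/2}$ gives

$$\int\chi^2g^2Y^{-1/2}\le C\int Y^{1/2}|\nabla\chi|^2.$$

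Finally, $Y\ge\delta/4$ wherever $h<3\delta/4$. We conclude that

$$\int_{B_1}g^2\le C\eta^{1/2},\qquad |B_1\cap\{h<3\delta/4\}|\le C\eta. \tag{14}$$

*Step 2: $w$ is close to an affine function.* Let $I(z,z')=\int_0^1g((1-s)z+sz')\,ds$. By a change of variables,

$$\int_{B_1}\int_{B_1}I\le C\int_{B_1}g\le C\eta^{1/4}.$$

By (14), we can choose $z_1\in B_1$ with $h(z_1)\ge3\delta/4$ and $\int_{B_1}I(z_1,\cdot)\le C\eta^{1/4}$. Then $I(z_1,z)\le\eta^{1/8}$ for all $z\in B_1$ outside a set $E$ with $|E|\le C\eta^{1/8}$.

Let $\ell$ be the affine function tangent to $w$ at $z_1$. Its gradient $\xi$ satisfies $|\xi|\le C$. Fix $z\notin E$ and move along the segment from $z_1$ to $z$. As long as $h>\delta/2$, we have $|\nabla w-\xi|\le2\eta^{1/8}$. For small $\eta$ this forces $h>5\delta/8$, so the estimate holds on the whole segment. Thus

$$|w-\ell|\le4\eta^{1/8}\qquad\text{on }B_1\setminus E.$$

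Take $\rho=C\eta^{1/(8(d+1))}$ with $|B_\rho|>|E|$. Given $z=(t,x)\in B_{1/2}$, choose points $z^\pm\in B_\rho((t\pm2\rho,x))\setminus E$. Since $h\le K$, inequality (8) gives

$$w(z^+)-C\rho\le w(z)\le w(z^-)+C\rho.$$

Hence $|w-\ell|\le C\rho$ throughout $B_{1/2}$.

*Step 3: conclusion.* Choose $c_0$, depending on $\delta$, so small that $|\nabla w-\xi|\le c_0$ implies $h\ge\delta/2$. The function $w-\ell$ solves the equation in (S) with $\mathsf b(\zeta)=\nabla^2G_\varepsilon(\xi+\zeta)$. By (F), the bounds on $\mathsf b$ for $|\zeta|\le c_0$ do not depend on $\varepsilon$. For a small $\eta=\eta(\delta)$, (S) gives $\|w-\ell\|_{C^2(B_{1/4})}\le c_0$. Since $r$ is bounded below in terms of $\eta$, scaling back proves the lemma. ∎

**Proposition 5.** Every normalized solution has the following properties in $B_{1/2}$.

- **(a)** $P\le K$, and $P$ has a universal modulus of continuity.
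- **(b)** On $O=\{P>0\}$, the function $\phi$ is smooth (analytic if $f$ is), and $\nabla\phi=(P-\frac12|v|^2,v)$. If $P(0)>\delta$, then $P\ge\delta/2$ and $|\nabla\phi|+|\nabla^2\phi|\le C_\delta$ in $B_{r_\delta}$.
- **(c)** $\int_{O\cap B_{1/2}}m|Dv|^2\le C$.

*Proof.* Take $w_j$ from Lemma 2 and write $h_j=h_{w_j}$. Fix $\delta$. For large $j$ and $z,z'\in B_{5/8}$ with $|z-z'|<r_\delta$, Lemma 4 gives

$$|(h_j)_+(z)-(h_j)_+(z')|\le\delta+C_\delta|z-z'|.$$

So $(h_j)_+$ converges uniformly on $B_{1/2}$ to a representative of $P$ that satisfies (a).

Near a point where $P>0$, the gradients $\nabla w_j$ are equi-Lipschitz and converge to $(P-\frac12|v|^2,v)$. This field is therefore the gradient of a $C^{1,1}$ function $w$. For $w$, the equation $\operatorname{div}J=0$ is a uniformly elliptic quasilinear equation. Hence $w$ is smooth, and analytic if $f$ is.

Since $D\phi=Dw$, the difference $\phi-w$ depends locally only on $t$. Moreover, $J\cdot\nabla w=m(P+\frac12|v|^2)$, so (4) gives

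$$0=\operatorname{div}((\phi-w)J)=m\,\partial_t(\phi-w).$$

Thus $\phi-w$ is locally constant, which proves (b).

For (c), write $w=w_j$ and $\mu=\mu_{\varepsilon_j}(h)$. In $B_{3/4}$ we have $\mu\le C$ and $\mu h\ge-1$. Testing (10) with $\chi^2w$ therefore bounds $\int_{B_{5/8}}\mu|Dw|^2$.

Next take a cutoff $\chi$ in $B_{5/8}$. Differentiate (10) in $x_i$, test with $\chi^2w_{x_i}$, and sum over $i$:

$$\begin{aligned}\int\chi^2\big(\mu_{\varepsilon_j}'(h)|Dh|^2+\mu|D^2w|^2\big)&=\sum_i\int\mu\,e\cdot\partial_{x_i}(w_{x_i}\nabla\chi^2)\\&\le\tfrac12\int\chi^2\mu|D^2w|^2+C\int_{B_{5/8}}\mu(1+|Dw|^2).\end{aligned}$$

Lower semicontinuity on compact subsets of $O$ gives (c). ∎

Part (c) is a local form of the Sobolev estimate in [10, 11].

## 4. Proof of Theorem A

By local normalization, every solution has a continuous density, and part 2 of Theorem A holds.

A *trajectory* is a maximal solution of $\dot\gamma=v(t,\gamma)$ whose graph lies in $O$. It is *complete* if neither end of its graph stays in a compact subset of $\Omega$. A point is *good* if it lies on a complete trajectory. Good points remain good under rescaling and under restriction to a smaller open set.

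**Lemma 6.** For every $t_*$, almost every point of $O\cap\{t=t_*\}$ is good. In particular, good points are dense in $O$.

*Proof.* Let $\gamma_x$ be the trajectory through $(t_*,x)$. Wherever the flow is defined, it is injective and transports $m(t_*)\,dx$ to $m(t)\,dx$. Hence, for compact $Q\subset\Omega$,

$$\int m(t_*,x)\int\big(1_Q|\operatorname{div}_xv|\big)(t,\gamma_x(t))\,dt\,dx\le\int_{Q\cap O}m|\operatorname{div}_xv|.$$

The right side is finite by Proposition 5(c). So for almost every $x$, the inner integral is finite for every $Q$ in a countable exhaustion of $\Omega$.

Along a trajectory, $\frac d{dt}\log m=-\operatorname{div}_xv$. If one end of such a $\gamma_x$ stayed in $Q$, then $m$ would be bounded below along that end. The end would then lie in a compact subset of $O$, contradicting maximality. ∎

Along a trajectory we have

$$\frac d{dt}\phi(t,\gamma(t))=P+\tfrac12|\dot\gamma|^2\ge\tfrac12|\dot\gamma|^2. \tag{15}$$

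Suppose the graph over $[s,t]$ lies in a convex open set where $P\le M$. Let $b=(\gamma(t)-\gamma(s))/(t-s)$ be the mean velocity. Comparing (15) with (8) gives

$$\frac1{t-s}\int_s^t|\dot\gamma-b|^2\le2M. \tag{16}$$

**Lemma 7.** Let $\gamma$ be a trajectory defined on $[t_*-2\tau,t_*+2\tau]$, with mean velocity $b$ on this interval. Define $X$ by (7), with $z_0=(t_*,\gamma(t_*))$. Suppose $P\le a^2/100$ in a convex open subset of $\Omega$ that contains $X(B_1)$ and this piece of the graph. Then the rescaled solution, with $c=\phi(z_0)$, is normalized.

*Proof.* After rescaling, we have $P\le1/100$, $\gamma(0)=0$, $\phi(0)=0$, and $\gamma(-2)=\gamma(2)=:y$. By (16),

$$|y|^2\le\int_{-2}^2|\dot\gamma|^2\le0.08,$$

so $|y|<0.3$. By (15), $\phi(-2,y)\le0\le\phi(2,y)$.

Let $(t,x)\in B_1$ be a Lebesgue point of $\phi$. Apply (8) from $(-2,y)$ to $(t,x)$, and from $(t,x)$ to $(2,y)$. This gives

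$$|\phi(t,x)|\le\tfrac12(1.3)^2+0.03<1.\qquad∎$$

**Lemma 8.** Let $\delta_0=1/800$. There is a universal $\tau\in(0,1)$ with the following property. Suppose a normalized solution has a good point at the origin, and $P(0)\le\delta_0$. Then there is $b$ with $|b|\le\sqrt{2/\tau}$ such that the rescaling (7) with $z_0=0$, $a=\frac12$ and $c=\phi(0)$ is again normalized.

*Proof.* By Proposition 5(a), there is a universal $\rho\le1/2$ such that $P\le1/400$ in $B_\rho$. Put $\tau=\rho^2/100$.

By (15) and $|\phi|\le1$, the trajectory through the origin satisfies $\int|\dot\gamma|^2\le4$. Hence $|\gamma(t)|\le2\sqrt{|t|}$, and for $|t|\le2\tau$ its graph stays in $B_{\rho/2}$. By completeness, it is defined on all of $[-2\tau,2\tau]$.

Its mean velocity on this interval satisfies $|b|\le\sqrt{2/\tau}$. Since $\tau(2+|b|)<\rho$, we have $X(B_1)\subset B_\rho$. Lemma 7 applies. ∎

**The iteration.** Take a normalized solution for which the origin is good. Since $P(0)>0$, there is a first integer $N\ge0$ with $4^NP(0)>\delta_0$.

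Apply Lemma 8 $N$ times. This gives normalized solutions $\phi_0=\phi,\phi_1,\dots,\phi_N$, associated with the maps

$$X_k(t,x)=\tau^k(t,\,tb_k+2^{-k}x),\qquad b_0=0,\qquad |b_{k+1}-b_k|\le C2^{-k}.$$

For $k\le N$, it follows that

$$P\le K4^{-k}\ \text{ on }X_k(B_{1/2}),\qquad |\phi-\phi(0)-\ell_{b_k}|\le2\tau^k4^{-k}\ \text{ on }X_k(B_1). \tag{17}$$

By Proposition 5(b), the functions $v_N$ and $\sqrt{P_N}$ are bounded and Lipschitz on $B_{r_*}$, where $r_*=r_{\delta_0}$, with universal constants. In particular $|v(0)-b_N|\le C2^{-N}$. Therefore

$$|v(0)-b_k|\le C2^{-k}\qquad(0\le k\le N). \tag{18}$$

The case $k=0$ gives $|v(0)|\le C$. By recentering and Lemma 6, every normalized solution satisfies $|v|\le C$ on $O\cap B_{1/2}$. Applying this bound to $\phi_k$ gives

$$|v-b_k|\le C2^{-k}\qquad\text{on }O\cap X_k(B_{1/2}),\quad k\le N. \tag{19}$$

Put $\varrho=\tau/2$, and define $\alpha$ by $\varrho^\alpha=1/2$. Since the $b_k$ are bounded, $|X_k^{-1}z|\le C\varrho^{-k}|z|$. Fix a universal $c>0$ with $Cc<r_*$. We claim that for $|z|\le c$,

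$$\begin{aligned}|\sqrt{P(z)}-\sqrt{P(0)}|&\le C|z|^\alpha,\\ |\nabla\phi(z)-\nabla\phi(0)|&\le C|z|^\alpha&&\text{if }z\in O,\\ |\phi(z)-\phi(0)-\nabla\phi(0)\cdot z|&\le C|z|^{1+\alpha}&&\text{if }z\in O.\end{aligned} \tag{20}$$

Choose $k$ with $c\varrho^{k+1}<|z|\le c\varrho^k$, so that $2^{-k}\le C|z|^\alpha$. Recall that $\nabla\phi=(P-\frac12|v|^2,v)$ on $O$.

If $k\le N$, all three bounds follow from (17)–(19). For the third, note that $\tau^k4^{-k}=\varrho^k2^{-k}$ and $|\nabla\ell_{b_k}-\nabla\phi(0)|\le C2^{-k}$.

If $k>N$, then $|X_N^{-1}z|<r_*\varrho^{k-N}$. The Lipschitz bounds for $v_N$ and $\sqrt{P_N}$ give

$$|\sqrt{P(z)}-\sqrt{P(0)}|+|v(z)-v(0)|\le C2^{-N}\varrho^{k-N}\le C2^{-k}.$$

This proves the first two bounds. The segment $[0,z]$ lies in $O$, so the third follows by integration.

By recentering, (20) holds around every good point of $B_{1/2}$. By density, it holds around every point of $O\cap B_{1/2}$. Since $P=0$ outside $O$, this proves part 1 and the quantitative estimate.

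The last two bounds in (20) are the hypotheses of Whitney's $C^{1,\alpha}$ extension theorem, locally on $\overline O$. A partition of unity then gives part 3. ∎

## 5. Proofs of the corollaries

**Proof of Corollary C.** By [19, §§6–7], the minimizer $(m,mv)$ is unique and comes from a weak solution, and a measure $\eta$ with the required marginals and integral curves exists. Its marginals are absolutely continuous, so we may use the smooth representative of $v$ on $O$.

By continuity, the marginal at time $1/2$ is given by the continuous density $m(1/2,\cdot)$. By Lemma 6, $\eta$-almost every curve $\gamma$ passes through a good point at that time. By uniqueness for ordinary differential equations, $\gamma$ agrees with the corresponding trajectory wherever the latter is defined. Since $\gamma$ is bounded, completeness forces that interval to be $(0,1)$.

Thus $\gamma$ is determined by $\gamma(1/2)$, and $\eta$ is unique. Distinct trajectories do not meet. Differentiating $\phi_t+\frac12|D\phi|^2=P$ in $x$ gives $\ddot\gamma=DP$. ∎

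**Proof of Corollary D.** The field is continuous by [2]. Where it is nonzero, $\psi$ is $C^1$ and the equation is locally uniformly elliptic, so $\psi$ is smooth.

Near a zero of the field, $\psi$ is Lipschitz and $P=\frac12(|D\psi|^2-1)_+$ is small. With $\theta=1/(s-1)$, the equation reads $\operatorname{div}_x(mD\psi)=0$, where

$$m^\theta=\big(\sqrt{1+2P}-1\big)(1+2P)^{-\theta/2}.$$

The right side is smooth in $P$ and has derivative $1$ at $P=0$. So $P=k(m^\theta)$ for a smooth $k$ with $k(0)=0$ and $k'>0$, which we may take to be affine near infinity.

The coupling $f(m)=k(m^\theta)$ satisfies (F). The Lipschitz function $\phi=\psi(x)-t/2$ satisfies (3) and (4). Theorem A now gives the result. ∎

## 6. Proof of Theorem B

In this section $f(m)=m^\theta$ and $\beta=2/(2+d\theta)\in(0,1)$. We work on a flat torus $\mathbb T$ and a time interval $I=(t_0,1)$, and we rescale at the end. We identify functions on $\mathbb T$ with periodic functions on $\mathbb R^d$.

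### 6.1. Periodic minimizers

Let $m_0,m_1$ be bounded densities with the same mean $\bar c>0$, prescribed at times $t_0$ and $1$.

Any bounded density $\rho$ with mean $\bar c$ can be joined to the constant $\bar c$ at finite cost. Indeed, for $0\le s\le1$, use the density $(1-s^2)\rho+s^2\bar c$ and the flux $2sD\Delta^{-1}(\rho-\bar c)$. After an affine change of time, the cost is bounded in terms of $\|\rho\|_\infty$, $\bar c$, the torus and the duration.

By Fenchel–Rockafellar duality and strict convexity (see [11, §2]), problem (2) has a unique minimizer $(m,mv)$. Its density is weakly continuous on $\bar I$, and

$$\min\mathcal B=\sup_{w\in C^1(\bar I\times\mathbb T)}\mathcal A(w),\qquad \mathcal A(w)=\int w(1)m_1-\int w(t_0)m_0-\iint F^*(h_w).$$

For every admissible $(m,v)$ of finite cost and every Lipschitz $w$, the continuity equation gives

$$\mathcal B(m,v)-\mathcal A(w)=\iint\mathcal E(w)\ge0. \tag{21}$$

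**Lemma 9.** The minimizer comes from a periodic weak solution in $I\times\mathbb R^d$.

*Proof.* Take a maximizing sequence $w_j$ with $\int w_j(t_0)m_0=0$, and write $h_j=h_{w_j}$. By (21), $\mathcal E(w_j)\to0$ in $L^1$. Passing to a subsequence, we may assume the convergence is a.e. and dominated. Since

$$\mathcal E(w_j)\ge\tfrac12F^*(h_j)+m(h_j)_--Cm^p,$$

we obtain

$$(h_j)_+\to P\text{ in }L^q,\qquad mh_j\to mP\text{ in }L^1,\qquad \sqrt m\,(Dw_j-v)\to0\text{ in }L^2.$$

Hence $J\cdot\nabla w_j\to m(P+\frac12|v|^2)$ in $L^1$.

We have $\int w_j(1)m_1\ge\mathcal A(w_j)\ge-C$. Apply (21) to a path joining $m_0$ to $\bar c$ on $[t_0,t]$, and to a path joining $\bar c$ to $m_1$ on $[t,1]$. This bounds $\int w_j(t)\,dx$ from both sides, locally uniformly in $t\in I$.

Now integrate the identity

$$\partial_tw_j+\tfrac12|Dw_j|^2+(h_j)_-=(h_j)_+.$$

It follows that $Dw_j$ is bounded in $L^2_{\rm loc}$ and $w_j$ is bounded in $W^{1,1}_{\rm loc}$. A subsequence converges a.e. and in $L^1_{\rm loc}$ to a function $\phi$, and $D\phi=v$ a.e. on $\{m>0\}$.

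Weak lower semicontinuity gives the inequality in (3). Passing to the limit in $\operatorname{div}(Z(w_j)J)=Z'(w_j)J\cdot\nabla w_j$ gives (4). ∎

By Theorem A and periodicity, $v$ is bounded on $O$ over compact time intervals. Hence complete trajectories are defined on all of $I$. By Lemma 6 and conservation of mass, their flow transports $m(s)\,dx$ onto $m(t)\,dx$ for all $s,t\in I$.

**Lemma 10.** The following bounds depend only on $d$, $\theta$, $I$, $\mathbb T$ and $\bar c$.

- **(a)** $P(t,x)\le C\operatorname{dist}(t,\partial I)^{2\beta-2}$.
- **(b)** Over compact time intervals, $P$ and $v|_O$ are bounded in $C^{0,\alpha}$.
- **(c)** Complete trajectories have a common modulus of continuity on $I$.

*Proof.* (a) Fix a compact interval $I'\subset I$, and put $\mathsf d(t)=\operatorname{dist}(t,\partial I')$. Choose a good point $z_*=(t_*,x_*)$ at which $\mathsf d^{2-2\beta}P$ is at least half its maximum over $I'\times\mathbb T$. Put $M=P(z_*)$ and $\tau=\mathsf d(t_*)/5$.

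Then $P\le8M$ for $|t-t_*|<\mathsf d(t_*)/2$. Lemma 7 with $a^2=800M$ gives a normalized solution with $\tilde P(0)=1/800$. By Proposition 5(a), $P(t_*,\cdot)\ge M/2$ on a ball of radius $c\tau\sqrt M$. Since the mass is fixed,

$$M^{1/\theta}\min(1,\tau\sqrt M)^d\le C.$$

Therefore $M\le C\tau^{2\beta-2}$. Let $I'\uparrow I$.

(b) Fix a complete trajectory, and normalize $\phi$ to vanish at its point over the midpoint of $I$. By (15), $\phi\le0$ on its earlier half and $\phi\ge0$ on its later half. Then (8), part (a) and periodicity bound $\phi$ over compact time intervals. Apply Theorem A.

(c) For $k\ge1$, let $I_k=t_0+|I|\,[2^{-k-2},2^{-k}]$. Consecutive intervals overlap in a fixed proportion. By (16) and (a), the mean velocities on $I_k$ and $I_{k+1}$ differ by at most $C2^{k(1-\beta)}$. The mean velocity on $I_1$ is bounded by (b).

Hence the mean of $|\dot\gamma|^2$ on $I_k$ is at most $C4^{k(1-\beta)}$, and $\int_{I_k}|\dot\gamma|\le C2^{-k\beta}$. These bounds are summable. The same argument at $t=1$, together with (b), proves (c). ∎

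In particular, complete trajectories extend continuously to $\bar I$, and their endpoints are distributed according to $m_0$ and $m_1$.

### 6.2. The data

We place expanding self-similar bumps along a row, and force them to supply a thin background at the final time. We will show that the trajectories then cannot cover the plane halfway between two neighbouring bumps.

The function

$$r(s)=s^\beta+(1-s)\beta s^{\beta-1}$$

decreases strictly from $+\infty$ to $1$ on $(0,1]$. For $k>0$, define $s_k$ by $r(s_k)=\sqrt{4+k^2}$, and put

$$\Psi(k,t_0)=\frac{k}{\sqrt{4+k^2}}\Big[(1-\beta)s_k^\beta+t_0\beta s_k^{\beta-1}\Big].$$

As $k\to\infty$, we have $\Psi(k,0)\to0$. Fix an integer $N\ge2$ with $\Psi(N,0)<\Psi(1,0)$, and let

$$\mathcal C=[-2,2]\times[-2N,2N]^{d-1},\qquad \mathbb T=\mathbb R^d/(4N\mathbb Z)^d.$$

Then fix $t_0\in(0,1)$ so small that

$$\Psi(N,t_0)<\Psi(1,t_0),\qquad r(t_0)>\operatorname{diam}\mathcal C. \tag{22}$$

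On $\bar I\times\mathcal C$, define

$$\bar\phi=\frac{\beta|x|^2}{2t}+\frac{\beta(1-\beta)}2\int_1^ts^{2\beta-2}\,ds,\qquad \bar P=(h_{\bar\phi})_+=\frac{\beta(1-\beta)}{2t^2}\big(t^{2\beta}-|x|^2\big)_+,$$

and $\bar m=\bar P^{1/\theta}$. Extend these functions periodically with cell $\mathcal C$. The extension of $\bar\phi$ is Lipschitz.

Since $(2-2\beta)/\theta=d\beta$, the density $\bar m$ equals $t^{-d\beta}$ times a function of $x/t^\beta$. It therefore solves the continuity equation with velocity $D\bar\phi=\beta x/t$. The gap (21) between this pair and $\bar\phi$ is zero.

Let $\bar c$ be the mean of $\bar m$. Let $\bar m_\varepsilon$ be its spatial convolution with a smooth radial mollifier of radius $\varepsilon$. Take the smooth positive data

$$m_0^\varepsilon=(1-\varepsilon^2)\bar m_\varepsilon(t_0)+\varepsilon^2\bar c,\qquad m_1^\varepsilon=(1-\varepsilon)\bar m_\varepsilon(1)+\varepsilon\bar c.$$

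Let $(m^\varepsilon,v^\varepsilon)$ be the corresponding minimizer.

We build a competitor as a convex combination of three density–flux pairs:

- the mollified self-similar solution, with weight $1-\varepsilon$;
- a path of bounded cost from $\bar m_\varepsilon(t_0)$ to $\bar c$, with weight $\varepsilon-\varepsilon^2$;
- the constant $\bar c$, with weight $\varepsilon^2$.

By convexity, $\mathcal B(m^\varepsilon,v^\varepsilon)\le\mathcal B(\bar m,D\bar\phi)+C\varepsilon$. The data converge uniformly, so the gap (21) between $(m^\varepsilon,v^\varepsilon)$ and $\bar\phi$ tends to zero. By (9), $m^\varepsilon\to\bar m$ in measure and $\iint m^\varepsilon|v^\varepsilon-D\bar\phi|^2\to0$. Lemma 10(b) upgrades this to

$$\begin{gathered}P^\varepsilon\to\bar P\quad\text{locally uniformly in }I\times\mathbb T,\\ v^\varepsilon\to\beta x/t\quad\text{locally uniformly in }\{t\in I,\ |x|<t^\beta\}.\end{gathered} \tag{23}$$

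### 6.3. Limits of trajectories

By uniqueness, the minimizer is symmetric under reflection in each face of $\mathcal C$. So $v^\varepsilon$ is tangent to the faces, and trajectories cannot cross them.

Let $\mathcal G_\varepsilon$ be the set of complete trajectories in the interior of $\mathcal C$. By Lemma 10(c), along a sequence $\varepsilon\to0$ their closures converge in Hausdorff distance to a compact set $\mathcal G\subset C(\bar I;\mathcal C)$. By Lemma 10(b), uniformly convergent sequences of these trajectories also converge in $C^1_{\rm loc}(I)$.

The curves of $\mathcal G$ have four properties.

**(i)** *If $t\in I$ and $|\gamma(t)|\le t^\beta$, then $\dot\gamma(t)=\beta\gamma(t)/t$.*

For $|\gamma(t)|<t^\beta$ this follows from (23). It extends to $|\gamma(t)|=t^\beta$ by the uniform Hölder bound for $v^\varepsilon$ on $\{m^\varepsilon>0\}$.

**(ii)** *A curve is affine on any interval where $|\gamma(t)|>t^\beta$.*

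This follows from (16) and (23).

**(iii)** *If $\gamma$ and $\tilde\gamma$ both lie in $\{x_1>1\}$ during $[s,t]\subset\bar I$, then*

$$(\gamma(t)-\tilde\gamma(t))\cdot(\gamma(s)-\tilde\gamma(s))\ge0.$$

By continuity, we may assume $[s,t]\subset I$. Over compact time intervals, $P^\varepsilon\to0$ uniformly in the slab $\{1<x_1<3\}$. Apply (15) to two approximating trajectories, and (8) to the two pairs with their endpoints exchanged. In the limit,

$$|\gamma(t)-\gamma(s)|^2+|\tilde\gamma(t)-\tilde\gamma(s)|^2\le|\gamma(t)-\tilde\gamma(s)|^2+|\tilde\gamma(t)-\gamma(s)|^2.$$

Expanding the squares gives the claim.

**(iv)** *Let $y\in\mathcal C$ with $|y|>1$, and define $s$ by $r(s)=|y|$. There is $\gamma_y\in\mathcal G$ that ends at $y$ and is affine on $[s,1]$ with velocity*

$$b(y)=\beta s^{\beta-1}\,y/|y|.$$

Any fixed ball inside $\mathcal C$ receives mass at least $c\varepsilon$ at time $1$. The mass starting outside $\operatorname{supp}\bar m_\varepsilon(t_0)$ is at most $C\varepsilon^2$. So for small $\varepsilon$, some trajectory of $\mathcal G_\varepsilon$ joins this support to the ball. By compactness, there is $\gamma_y\in\mathcal G$ with $|\gamma_y(t_0)|\le t_0^\beta$ and $\gamma_y(1)=y$.

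Let $s'<1$ be the last time at which $|\gamma_y(s')|\le(s')^\beta$, and write $\gamma_y(s')=(s')^\beta\nu$ with $|\nu|=1$. By (ii), the curve has a constant velocity $b$ on $[s',1]$. Since it stays outside the expanding ball, $b\cdot\nu\ge\beta(s')^{\beta-1}$. Thus $|y|\ge y\cdot\nu\ge r(s')$, and (22) forces $s'>t_0$.

Property (i) now gives $b=\beta(s')^{\beta-1}\nu$. Hence $y=r(s')\nu$ and $s'=s$, which proves (iv).

### 6.4. The vacuum

Let $\Pi=\mathcal C\cap\{x_1=2\}$. We claim that some point of $I\times\Pi$ lies on no curve of $\mathcal G$.

Suppose not. Consider a curve of $\mathcal G$ that meets $\Pi$ at a time in $I$. Near that time it is affine by (ii), and its first coordinate has a maximum there. So it stays in $\Pi$ nearby. By connectedness, it lies in $\Pi$ and is affine on all of $\bar I$.

Given $y\in\Pi$, take such curves through $(t,y)$ and let $t\uparrow1$. By compactness, we obtain an affine curve $\lambda_y\in\mathcal G$ that lies in $\Pi$ and ends at $y$.

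Let $y=2e_1+ke_2$ with $k\in\{1,N\}$. Apply (iii) to $\lambda_y$ and $\gamma_{y+\eta e_2}$ on a short fixed interval $[1-\tau,1]$. For small $|\eta|$, this gives

$$\eta\,e_2\cdot\big(\gamma_{y+\eta e_2}(1-\tau)-\lambda_y(1-\tau)\big)\ge0.$$

Divide by $|\eta|$ and let $\eta\to0$ from both sides. Since $b$ is continuous, we get $\dot\lambda_y\cdot e_2=b(y)\cdot e_2$. Consequently

$$\lambda_y(t_0)\cdot e_2=k-(1-t_0)\beta s_k^{\beta-1}\frac{k}{\sqrt{4+k^2}}=\Psi(k,t_0).$$

Now apply (iii) on $[t_0,1]$ to the two lines with $k=1$ and $k=N$. It gives $\Psi(N,t_0)\ge\Psi(1,t_0)$, contradicting (22). This proves the claim.

By compactness of $\mathcal G$ and Hausdorff convergence, the point given by the claim has a neighbourhood $V$ that no curve of $\mathcal G_\varepsilon$ meets, for all small $\varepsilon$ in our sequence. Good points are dense in $\{m^\varepsilon>0\}$. Therefore $m^\varepsilon=0$ on the nonempty open set $V\cap(I\times\operatorname{int}\mathcal C)$.

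Fix such an $\varepsilon$. Apply (7) with $z_0=(t_0,0)$, $b=0$, $a^{2/\theta}=\bar c$ and $\tau a=4N$. This multiplies $\mathcal B$ by a constant. It produces smooth positive probability densities on the unit torus, with horizon $T=(1-t_0)/\tau$, whose minimizer vanishes on an open set.

Finally, suppose these data admitted a classical solution. Its gap (21) would be zero, so it would be the minimizer. But its density would be positive everywhere, because it is the transport of a positive density by a Lipschitz vector field. This contradiction completes the proof. ∎
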